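\documentclass[12pt, reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath, amsthm, amssymb, enumitem, booktabs}
\usepackage[parfill]{parskip}
\usepackage[colorlinks,citecolor=cyan,linkcolor=magenta]{hyperref}
\usepackage[nameinlink]{cleveref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HF}{\widehat{HF}}
\newcommand{\wt}{\widetilde}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\lk}{lk}

\begin{document}

\title[Fixed points and lens space surgeries]{Heegaard Floer theory and pseudo-Anosov braids: fixed points and the Berge conjecture in $S^1\times S^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

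\begin{abstract}
The Berge conjecture for $S^1\times S^2$ predicts that every knot with a longitudinal lens space surgery is doubly primitive. By work of Greene, Liang, and Luecke, the dual of such a knot is homologous to the dual of a knot in one of seven known families. We prove the conjecture unless this known knot is sporadic or a Berge--Gabai knot of type III. In particular, the conjecture holds for every lens space outside one of Lisca's four families.

Heegaard Floer homology shows that the monodromy of the knot has exactly two fixed points. Using holomorphic curves and the Poincar\'e--Birkhoff theorem, we show that in the main cases a surgery on one of the corresponding closed orbits turns the knot into a torus knot. We then determine the position of that orbit.
\end{abstract}

\maketitle

\section{Introduction}

A knot in a closed 3-manifold is called \emph{doubly primitive} if it lies on a genus two Heegaard surface and each handlebody has a compressing disc meeting it once. Surgery along the surface slope then gives a lens space. The Berge conjecture asserts that all integral lens space surgeries on knots in $S^3$ arise this way. Its analogue for $S^1\times S^2$ is the following.

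\begin{conj}[Greene \cite{Gre13}, Baker--Buck--Lecuona \cite{BBL16}]\label{conj:berge}
A knot $K\subset S^1\times S^2$ with a longitudinal surgery to a lens space $L$ is doubly primitive.
\end{conj}

The homological part of this problem is settled. By Lisca's work \cite{Lis07}, in the form given in \cite{BBL16}, there are integers $m,b$ such that, up to orientation, $L$ is one of
\begin{enumerate}[label=(L\arabic*)]
\item $L(m^2,mb+1)$ with $\gcd(m,b)=1$;
\item $L(m^2,mb+1)$ with $\gcd(m,b)=2$;
\item $L(m^2,b(m-1))$ with $b$ an odd divisor of $m-1$;
\item $L(m^2,b(m-1))$ with $b$ a divisor of $2m+1$.
\end{enumerate}
Baker, Buck, and Lecuona described seven families of doubly primitive knots: the Berge--Gabai knots BGI--BGV, the knots GOFK on genus one fibers, and the sporadic knots SPOR. Greene, Liang, and Luecke \cite{GLL26} proved that the dual knot $K^*\subset L$ is always homologous to the dual of one of these. We say that $K$ has the corresponding \emph{homological type}. What remains is to pass from homology to isotopy.

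Dynamics offers a way to do this, because Heegaard Floer homology counts closed orbits of pseudo-Anosov flows. Ni \cite{Ni22} and Ghiggini--Spano \cite{GS22} showed that it counts the fixed points of a monodromy. Alfieri and Tsang \cite{AT25} showed that, after the singular orbits are drilled out, it counts the orbits of least period. Baldwin and Sivek \cite{BS26} deduced from the fixed point count that the monodromy of $K$ has exactly two fixed points, and used this to prove \Cref{conj:berge} for $|m|\le 5$. In this paper we use these two fixed points to identify $K$ for arbitrarily large $m$.

\subsection{The main theorem}

\begin{thm}\label{thm:main}
Let $K\subset S^1\times S^2$ be a knot with a longitudinal lens space surgery. If $K$ does not have homological type \emph{BGIII} or \emph{SPOR}, then $K$ is doubly primitive and $K^*$ is a simple knot.
\end{thm}

Both excluded types occur only in the family (L3).

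\begin{cor}\label{cor:lens}
\Cref{conj:berge} holds whenever $L$ does not belong to \emph{(L3)}.
\end{cor}

We do not prove \Cref{conj:berge} in full. In \Cref{subsec:remaining} we explain where the argument stops for the two remaining types.

The theorem also gives cases of the conjecture of Baker, Grigsby, and Hedden \cite{BGH08} that Floer simple knots in lens spaces are simple.

\begin{cor}\label{cor:simple}
Let $J_0\subset L$ be a simple knot with a longitudinal $S^1\times S^2$ surgery, not of homological type \emph{BGIII} or \emph{SPOR}. Then every Floer simple knot homologous to $J_0$ is isotopic to $J_0$.
\end{cor}

\subsection{Surgery on a fixed point}

The knot $K$ is a closed spherical braid on $n=|m|$ strands. The \emph{period} of a class in $H_1(L)$ is its intersection number with a fiber, taken modulo $n$. If both Heegaard cores of $L$ have period $\pm1$, a combinatorial argument suffices; see \Cref{sec:scharlemann}. The other cases rest on the following result.

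\begin{thm}\label{thm:surgery}
Let $K$ be as in \Cref{thm:main}. Suppose that $K$ is hyperbolic and that some core of $L$ has period different from $\pm1$. Then the suspensions of the two fixed points can be labeled $x$ and $y$ so that a longitudinal surgery on $y$ turns
\begin{itemize}
\item $S^1\times S^2$ into $S^3$,
\item $K$ into a torus knot $T(d,k)$ with $2\le d<k$, or its mirror,
\item the lens space slope into the cabling slope, and
\item $x$ into the axis of the standard $d$-strand braid.
\end{itemize}
\end{thm}

The proof goes as follows. The fibration of $L\setminus K^*$ supports a tight contact structure for each orientation of $L$. We fill both by linear plumbings and join the fillings into a closed symplectic manifold. The homology class of $K^*$ determines the Chern classes of the fillings. It turns out that, in one plumbing, all spheres but one can be made symplectic at once, and that the meridian of the remaining sphere has period $\pm1$. This produces a holomorphic disc bounded by a fixed point. Removing the disc gives a concordance from an algebraic link to $K\cup x$.

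Such a concordance forces the two links to agree, provided that $K\cup x$ is fibered in the appropriate class after the surgery. This is where the exact count of fixed points is used. If the class were not fibered, the Poincar\'e--Birkhoff theorem would produce a third fixed point.

\begin{eg}
For $L(64,19)$, with a core of period $1$, one of the plumbings that occurs has weights $(2,4,\underline{4},2,2)$. Deleting the underlined vertex leaves chains of determinants $7$ and $3$. The surgery of \Cref{thm:surgery} turns the $8$-strand braid $K$ into $T(3,7)$.
\end{eg}

In \Cref{sec:position} we show that $y$ is a torus knot in $L$, and then that $K^*$ is $1$-bridge.

\subsection{Relation with earlier work}

Besides the case $|m|\le5$ in \cite{BS26}, \Cref{conj:berge} was known for non-hyperbolic knots \cite{BBL16} and for knots of tunnel number one \cite{LMP}.

Several of our tools are adapted from other settings. The symplectic handle is Eliashberg's \cite{Eli04}. Fillings of planar spinal open books were related to Lefschetz fibrations by Lisi, Van Horn-Morris, and Wendl \cite{LVW}, and to complements of multisections by Min, Roy, and Wang \cite{MRW}. Deleting a vertex to obtain universally tight lens spaces is central in the work of Etnyre--Roy \cite{ER21} and Christian--Li \cite{CL}. \Cref{lemma:ribbon} is a version of Gordon's argument for ribbon concordances \cite{Gor81}. Intersecting a Seifert surface with a thin Heegaard torus is Baker's approach to the Berge conjecture \cite{Bak06}. The orbit $y$ plays the role of a seiferter in the sense of Deruelle, Miyazaki, and Motegi \cite{DMM12}.

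{\bf Notational conventions.} We write $N(\cdot)$ for a regular neighborhood, open or closed as appropriate. Floer homology has $\Z/2$ coefficients. In a list of weights, $2^{s}$ stands for $s$ copies of $2$, and $(3,2^{-1},3)$ stands for $(4)$. For a nonzero $\rho\in\Z/n$, its representative in $(0,n)$ is $\{\rho\}$.

\section{Background material}

\subsection{Spherical braids}

Let $M$ be the exterior of $K$, with meridian $\mu$ and surgery slope $\lambda$. The knot $K$ is a closed spherical braid on $n$ strands, $H_1(L)\cong\Z/n^2$, and $\mu=\pm[K^*]$ has order $n$; see \cite{BBL16} and \cite[Proposition 2.1]{BS26}. A fiber $F$ of $M$ is a sphere with $n$ holes, whose boundary circles are coherently oriented meridians. Intersection with $F$ defines the period $H_1(M)\to\Z$, which descends to $\rho\colon H_1(L)\to\Z/n$. Up to sign, $\rho$ is $n$ times the linking number with $K^*$.

The knot $K^*$ is \emph{$1$-bridge} if it meets each solid torus of a genus one splitting in one trivial arc. In that case $K$ is doubly primitive and $K^*$ is simple. The non-hyperbolic $K$ are torus knots and their $(2,\pm1)$-cables, and \Cref{thm:main} holds for them. For these facts see \cite[Section 1]{BBL16}. \emph{Until \Cref{sec:applications} we assume that $K$ is hyperbolic.}

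\begin{thm}[Greene--Liang--Luecke {\cite[Section 1]{GLL26}}]\label{thm:classes}
One of the following holds, where $L=\pm L(m^2,q)$ is written as in \emph{(L1)--(L4)}.
\begin{itemize}
\item \emph{BGI, BGII:} $L$ is in \emph{(L1)} or \emph{(L2)}, and both cores have period $\pm1$.
\item \emph{GOFK:} $L$ is in \emph{(L1)}, and both cores have period $\pm b$.
\item \emph{BGIII, BGIV, BGV:} one core has period $\pm1$, and the other is homologous to $\pm q'$ times it. For \emph{BGIV}, $L$ is in \emph{(L4)} and $q'=q^{\pm1}$. For \emph{BGIII} and \emph{BGV}, $L$ is in \emph{(L3)}, with $q'=q$ and $q'=q^{-1}$ respectively.
\item \emph{SPOR:} $L$ is in \emph{(L3)} with $m=1-2b$, and $[K^*]$ is $\pm2m$ times a core.
\end{itemize}
\end{thm}

Here we have converted the homology classes listed in \cite{BBL16,GLL26} into periods, using that the two cores have linking number $\pm1/n^2$.

\subsection{Input from Heegaard Floer homology}

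A knot $J$ in a rational homology sphere $Y$ is \emph{Floer simple} if $\dim\widehat{HFK}(Y,J)=|H_1(Y)|$.

\begin{thm}[Rasmussen--Rasmussen {\cite[Theorem 1.6, Corollary 3.6]{RR17}}, Ni--Wu {\cite[Theorem 1.2]{NW14}}]\label{thm:floersimple}
Suppose the exterior of $J\subset Y$ has at least two L-space fillings. Then the L-space slopes form an interval that omits the rational longitude. If the meridian of $J$ is in the interior of this interval, then $J$ is Floer simple. A Floer simple knot minimizes the rational genus in its homology class.
\end{thm}

The knot $K^*$ is Floer simple \cite{GLL26}. It is the binding of a rational open book, which supports a contact structure on each of $L$ and $-L$ \cite{BEV12}. By Hedden--Plamenevskaya \cite[Theorem 1.1]{HP13}, the contact invariant is the image in $\HF$ of the generator at the bottom of the knot filtration. For a Floer simple knot this image is nonzero. Hence \emph{both contact structures are tight}.

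Let $\phi$ be the pseudo-Anosov monodromy of $M$, viewed as a homeomorphism of $S^2$ that cyclically permutes $n$ marked points.

\begin{thm}[Baldwin--Sivek {\cite[Theorem 1.5]{BS26}}]\label{thm:two}
The map $\phi$ has exactly two fixed points.
\end{thm}

The two indices are at most $1$ and add up to $2$. So both equal $1$, and $\phi$ rotates the prongs at each fixed point nontrivially.

\subsection{Linear plumbings}\label{subsec:plumbing}

Let $P_+$ be the negative definite linear plumbing bounded by $L$. Its spheres $v_1,\dots,v_r$ satisfy $v_i^2=-a_i\le-2$ and $v_i\cdot v_{i+1}=1$. Their meridians $\nu_i\in H_1(L)$ satisfy
\begin{equation}\label{eq:recursion}
\nu_{i+1}=a_i\nu_i-\nu_{i-1},\qquad \nu_0=\nu_{r+1}=0,
\end{equation}
and $\nu_1,\nu_r$ are the cores. Put $\rho_i=\rho(\nu_i)$.

Let $P_-$ be the dual plumbing, bounded by $-L$. The closed manifold $P_+\cup P_-$ has the standard negative diagonal form. Each $v_i$ is a sum of $a_i$ orthogonal vectors of square $-1$. Consecutive spheres share one such vector up to sign, and there are no other overlaps. A class $e\in H_2(P_+\cup P_-)$ meets $L$ in the class $\partial e=\sum_i(e\cdot v_i)\nu_i$.

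By Honda \cite{Hon00}, every tight contact structure on $L$ bounds a Stein structure on $P_+$, given by a Legendrian chain of unknots. It is determined by its $\mathrm{spin}^c$ structure.

\section{Scharlemann discs}\label{sec:scharlemann}

Let $T$ be a Heegaard torus of $L$ transverse to $K^*$. Let $V$ be a solid torus bounded by $T$, and $\kappa$ an arc of $K^*\cap V$. A \emph{Scharlemann disc} on $\kappa$ is a disc in a fiber whose boundary alternates between $h\ge2$ arcs on $\partial N(\kappa)$, its \emph{corners}, and $h$ arcs on $T$, and whose interior meets $T$ only in circles. Note that $h\le n$.

\begin{lemma}\label{lemma:core}
If there is a Scharlemann disc on an arc in $V$, and the core of $V$ has period $\pm1$, then $K^*$ is $1$-bridge.
\end{lemma}

\begin{proof}
We shall find a core of $L$ that lies in $M$ and meets each fiber once. Its exteriors in $S^1\times S^2$ and in $L$ are then both solid tori. By Gabai's theorem on surgery in solid tori \cite{Gab89}, $K^*$ is a $0$- or $1$-bridge braid in the second of these, which proves the lemma.

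Let $Q$ be the disc, and $\Lambda\subset T$ the graph formed by $\partial\kappa$ and the edges of $Q$. To recognize a core of $L$ we may ignore the part of $K^*$ outside $\kappa$. Innermost disc exchanges replace $Q$ by a disc $Q'$, equal to $Q$ near the boundary, whose interior misses $\kappa$ and meets $T$ only in circles that are essential in $T\setminus\Lambda$.

The graph $\Lambda$ does not lie in a disc of $T$. Otherwise a neighborhood of $\kappa$, $Q'$, and a smallest such disc would be a punctured lens space of order $h<n^2$ in $L$. If a circle remained, an innermost one would bound a meridian disc. Compressing $T$ along it would give a sphere containing $\Lambda$, and the same contradiction. So $Q'$ lies in $H=V\setminus N(\kappa)$.

The meridian $\lambda$ of $\kappa$ crosses $Q'$ exactly $h$ times, always in the same direction. Let $H'$ be $H$ cut along $Q'$. Then $\pi_1V$ is the quotient of $\pi_1H'*\Z$ by a relator that is positive in the new generator. By Levin's theorem \cite{Lev62}, $\pi_1H'$ injects into $\pi_1V=\Z$. So $H'$ is a solid torus, and $\lambda$ is a primitive element of the rank two free group $\pi_1H$.

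The corners cut $\lambda$ into $h$ arcs. Close each arc by a chord of $Q$ lying near $\partial Q$. This gives $h$ loops in $M$, isotopic to closed braids, whose periods are positive and add up to $n$. By the normal form for primitive elements \cite{CMZ81}, these loops represent just two classes $U_0,U_1$, which form a basis of $H_1(H)$. Let $U_i$ occur $h_i>0$ times.

In $H_1(V)=\Z$ we have $U_0=\pm h_1$ and $U_1=\mp h_0$. After exchanging the indices if necessary, the periods of the loops are therefore $h_1$ and $n-h_0$. Hence
\[n=h_0h_1+h_1(n-h_0)=h_1n,\]
so $h_1=1$, and the loops of class $U_0$ have period one.

On the torus $\partial H'$, the arcs of class $U_0$ and the two copies of $Q'$ lie in a disc or in a meridional annulus. Thus $H'$ has a meridian disc that misses them and meets the single remaining arc once. The $2$-handle $N(\kappa)$ cancels the $1$-handle dual to this disc. What is left is a solid torus with meridian disc $Q'$, and a loop of class $U_0$ is its core.
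\end{proof}

\begin{prop}\label{prop:bothcores}
If both cores of $L$ have period $\pm1$, then $K^*$ is $1$-bridge.
\end{prop}

\begin{proof}
Put $K^*$ in thin position with respect to the Heegaard tori. Since $K^*$ is not a torus knot, some level torus $T$ meets $K^*$ and meets $F$ in no boundary-parallel arc of $F$; see \cite[Section 4]{Gab87} and \cite{Bak06}. All vertices of the graph $T\cap F$ on the sphere have the same sign. Following the edges that leave the vertices at a fixed label, we find a cycle. By \cite[Lemma 2.6.2]{CGLS} there is a Scharlemann disc, and \Cref{lemma:core} applies on either side of $T$.
\end{proof}

\section{A closed symplectic manifold}\label{sec:closed}

\subsection{Construction}\label{subsec:construction}

Give $P_\pm$ symplectic forms that strongly fill the two tight contact structures. Near $K^*\subset L$ choose coordinates $(z,\varrho,\theta)$ in which the fibration is $n\theta$ and a supporting contact form is $\alpha=g_1(\varrho)\,dz+g_2(\varrho)\,d\theta$, with $g_1'<0<g_2'$ for $\varrho>0$. After adding a collar and rescaling $\alpha$, the form near $\partial P_+$ is $d(e^\tau\alpha)$, $\tau\le0$. The moment map $(p_1,p_2)=e^\tau(g_1,g_2)$ sends a neighborhood of $K^*$ in $L$ to an arc $\Gamma$ starting at $(g_1(0),0)$.

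Choose $A>g_1(0)$ and a second arc $\Gamma'$ to the right of $\Gamma$. We let $\Gamma'$ start horizontally at a point $(A,\epsilon)$, have $p_1$ strictly decreasing, and eventually merge with $\Gamma$. Glue to $P_+$ the toric domain over the region bounded by $\Gamma$, $\Gamma'$, $\{p_2=0\}$, and $\{p_1=A\}$, collapsing $\partial_\theta$ over $p_2=0$ and $\partial_z$ over $p_1=A$.

This attaches a symplectic $2$-handle along $K^*$ with framing $\mu$. The new boundary is $S^1\times S^2$, and its spheres are symplectic because $p_1$ is monotone on $\Gamma'$. The cocore lies over $p_1=A$. It is a symplectic disc with boundary $K$ and framing $\lambda$. Do the same with $P_-$, and rescale so that the spheres on the two sides have equal area.

Smooth $\phi$ near its singularities to an area-preserving diffeomorphism that still permutes the marked points. All its fixed points lie in small discs around the two fixed points of $\phi$. Let $\widehat M\cong S^1\times S^2$ be its mapping torus, with circle coordinate $t$ and closed $2$-form $\Omega$ induced by the area form. The \emph{neck} is
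\[\big([0,R]\times\widehat M,\ \Omega+ds\wedge dt\big).\]
Join its two ends to the two pieces above. For this, interpolate between the cohomologous fiberwise area forms on a collar and add a large multiple of $ds\wedge dt$, as in Thurston's construction.

We obtain a closed symplectic manifold $Z$. Let $\Phi$ be the class of a sphere in the neck. The two cocores and the cylinder over $K$ form a symplectic sphere $C$, with
\[C^2=\Phi^2=0,\qquad C\cdot\Phi=n.\]
Moreover $Z\setminus N(C)=(P_+\cup P_-)\setminus N(K^*)$.

\subsection{The Chern class}

By McDuff's theorem \cite{McD90}, $Z$ is a blow-up of a ruled surface with fiber $C$. Consequently each vector $e\in H_2(P_+\cup P_-)=C^\perp/\Z C$ of square $-1$ lifts to a class $\wt e$ such that both $\wt e$ and $C-\wt e$ are classes of symplectic exceptional spheres. Both pair nonnegatively with $\Phi$, and $\Phi\cdot\wt e\equiv\rho(\partial e)$ modulo $n$. Therefore
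\begin{equation}\label{eq:degree}
\Phi\cdot\wt e=\{\rho(\partial e)\}\qquad\text{whenever }\rho(\partial e)\ne0.
\end{equation}

\begin{lemma}\label{lemma:chern}
If the three residues below are nonzero, then $\langle c_1,v_i\rangle=2N_i-a_i$, where
\[nN_i=\{\rho_i-\rho_{i-1}\}+(a_i-2)\{\rho_i\}+\{\rho_i-\rho_{i+1}\}.\]
\end{lemma}

\begin{proof}
The class $-v_i$ is the sum of the $a_i$ vectors $e$ of square $-1$ with $e\cdot v_i=1$. Their boundaries are $\nu_i-\nu_{i-1}$, $\nu_i-\nu_{i+1}$, and $a_i-2$ copies of $\nu_i$. Their lifts add up to $-v_i+NC$ for some $N$. Pairing with $\Phi$ gives $N=N_i$. Pairing with $c_1$ gives $a_i=-\langle c_1,v_i\rangle+2N$.
\end{proof}

\begin{defn}[Coherent chains]
A subchain of $v_1,\dots,v_r$ is \emph{coherent} if $\langle c_1,v_i\rangle=2-a_i$ for all of its vertices, or $\langle c_1,v_i\rangle=a_i-2$ for all of its vertices.
\end{defn}

We apply this definition with the Stein structure on $P_+$. By the bound on rotation numbers of Legendrian unknots, a vertex of weight $2$ satisfies both equations, and a vertex of weight $3$ satisfies one of them.

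\subsection{The central vertex}

\begin{prop}\label{prop:center}
Let $K$ be as in \Cref{thm:surgery}. For one orientation of $L$, there is a vertex $v_c$ with $a_c\ge3$ whose removal leaves two coherent chains: a \emph{long chain} of determinant $k$ and a \emph{short chain} of determinant $d$, with $2\le d<k$. Furthermore:
\begin{enumerate}
\item There are orthogonal vectors $e_x,e_y$ of square $-1$ such that $e_x$ is orthogonal to the short chain, $e_y$ is orthogonal to both chains, and $e_y\cdot v_c=\pm1$.
\item The classes $\partial e_x,\partial e_y$ have period $1$, and $k(\partial e_x-\partial e_y)=-n\,\partial e_y$.
\item Either $2d<\min(k,n)$, or $2d>n$ and $k=n-1$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Types BGIV and BGV.} Number the vertices so that $\rho_1=1$. Then $\nu_r=\pm q'\nu_1$, and $\pm q'$ determines the chain up to passing to the dual chain.

If $bb'=2m+1$, then $b(m-1)\cdot b'(m-1)\equiv1$ modulo $m^2$. So in type BGIV we have $q'=\pm B(m-1)$ for a positive divisor $B$ of $2m+1$. If $B=1$ or $B=|2m+1|$, both cores have period $\pm1$. If $B=3$, then $3\mid m-1$ and $K$ has type BGIII. Thus $B=2s+3$ and $|2m+1|=(2s+3)(2t+3)$, with $s\ge1$ and $t\ge0$.

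In type BGV we have $q'=\pm B(2m+1)$ with $B=|(m-1)/b|$. If $B=1$ or $|b|=1$, both cores have period $\pm1$. Thus $B=t+2$ and $|b|=2s+3$, with $s,t\ge0$.

There are four cases, according to the type and the sign of $m$. The vertex $v_c$ is underlined, and the long chain is on its left.

\begin{center}\footnotesize
\begin{tabular}{lllll}
\toprule
weights & $n$ & $k$ & $d$ & $\nu_r/\nu_1$\\
\midrule
$(2^s,4,2^t,\underline{s+3},2,t+2)$ & $2n-1=(2s+3)(2t+3)$ & $n-1$ & $2t+3$ & $(2s+3)(n+1)$\\
$(2^s,3,t+2,\underline{s+2},3,2^t)$ & $2n+1=(2s+3)(2t+3)$ & $n+1$ & $2t+3$ & $-(2s+3)(n-1)$\\
$(2^t,3,2^{s-1},3,\underline{t+3},2,s+2)$ & $n+1=(t+2)(2s+3)$ & $n-1$ & $2s+3$ & $(t+2)(2n-1)$\\
$(2^{t+1},s+3,2,\underline{t+3},3,2^s)$ & $n-1=(t+2)(2s+3)$ & $n+1$ & $2s+3$ & $-(t+2)(2n+1)$\\
\bottomrule
\end{tabular}
\end{center}

To check a row, run the recursion \eqref{eq:recursion} in the integers, starting from $u_0=0$ and $u_1=1$. It gives $u_c=k$ and $u_{r+1}=n^2$, and $u_r$ is congruent modulo $n^2$ to the entry in the last column.

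For $1\le i<c$, the numbers $u_i$, $u_i-u_{i-1}$, and $u_{i+1}-u_i$ lie in $(0,n)$. Hence
\[nN_i=(u_i-u_{i-1})+(a_i-2)u_i+(n+u_i-u_{i+1})=n,\]
and the long chain is coherent. In rows 2 and 4 the short chain is coherent because its only weight other than $2$ is a $3$. In row 1 we have $(\rho_{r-1},\rho_r)=(s+1,2s+3)$, so $N_r=1$. In row 3 we have $(\rho_{r-1},\rho_r)=((s+1)(t+2)-1,-t-2)$, so $N_r=s+1=a_r-1$. These short chains are coherent too.

Write $k=n+\varepsilon$. Let $e_x$ be a vector meeting only $v_1$, with $\partial e_x=\nu_1$. Let $e_y$ be a vector meeting only $v_c$, with $\partial e_y=\varepsilon\nu_c=(1+\varepsilon n)\nu_1$. Then (1) and (2) hold. The first alternative in (3) holds except in row 3 with $t=0$, where the second holds.

\emph{Type GOFK.} Since $b\not\equiv\pm1$, there is $d$ with $2\le d<n/2$ and $bd\equiv\pm1$ modulo $n$. Expand $n/d=[b_1,\dots,b_l]$ and $n/(n-d)=[b'_1,\dots,b'_j]$ as negative continued fractions. Note that $b_1\ge3$. For one orientation the weights are
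\[(b'_j,\dots,b'_1,2,\underline{b_1},b_2,\dots,b_l).\]
The two chains have determinants $k=n+d$ and $d$. We have $\nu_c=d\nu_r$ and $\nu_{c-1}=n\nu_r$, so we may assume $\rho_c=1$ and $\rho_{c-1}=0$.

Reading to the right from $v_{c-1}$, the periods are $0,1,b_1,\dots$, and they increase while staying below $n$. Reading to the left, they are the negatives of such a sequence. The computation above shows that both chains are coherent. Take $e_y$ meeting only $v_c$, with $\partial e_y=d\nu_r$. Take $e_x$ shared by $v_{c-1}$ and $v_c$, with $\partial e_x=(d-n)\nu_r$. Then (1)--(3) hold.
\end{proof}

The class $\nu_c$ generates $H_1(L)$, and it is a multiple of each core by $k$ and $d$ respectively. So $d$ and $k$ are prime to $n$.

We now change the symplectic form on $P_+$. Up to conjugation, the Stein subdomain given by a coherent chain has the same Chern class as the minimal resolution of the corresponding cyclic quotient singularity. By Honda's classification the two have the same contact boundary. Replace both subdomains by these resolutions, join them by a Weinstein $1$-handle, and reattach the Weinstein $2$-handle for $v_c$.

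The result is again $P_+$, and it strongly fills the same contact structure. Now each of the two chains, suitably oriented, consists of symplectic spheres meeting positively. We call them \emph{chain spheres}, and we build $Z$ from this filling from now on.

\section{Surgery on a fixed point}\label{sec:surgery}

In this section we prove \Cref{thm:surgery}.

\subsection{Two holomorphic discs}

Choose a tame almost complex structure $J$ on $Z$ for which $C$ and the chain spheres are holomorphic. On the neck, let $J$ be $s$-invariant, preserve the spheres, and send $\partial_s$ to the suspension vector field. Outside the neck, let $J$ be independent of $R$, and generic subject to these conditions.

The class $\Phi$ has a smooth holomorphic representative of square zero. We use the following standard consequences; see \cite{McD90}, \cite{LZ15}, and \cite[Section 4.2]{ABEHS}. Every point of $Z$ lies on a unique stable curve of class $\Phi$, which we call a \emph{ruling}. All but finitely many rulings are smooth, and these form a sphere bundle. Each broken ruling is a tree of embedded spheres whose weighted graph is that of a fiber of a blown-up ruled surface.

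Each chain sphere lies in a broken ruling, because it pairs trivially with $\Phi$. By genericity, all other components of broken rulings have square $-1$. These other components all meet $C$, since $H_2(P_\pm)$ has no class of square $-1$.

For $s\in[0,R]$, let $X$ be the part of $Z$ on the $P_+$ side of $\{s\}\times\widehat M$, and put $D=C\cap X$. Then $D$ is a disc, and $X\setminus N(D)\cong P_+$.

\begin{lemma}\label{lemma:sections}
For large $R$ and suitable $s$, there are disjoint holomorphic discs $\Delta_x,\Delta_y\subset X\setminus D$ with the following properties.
\begin{enumerate}
\item Each meets every ruling in $X$ once.
\item Their boundaries are isotopic in $M$ to the two fixed orbits $x\cup y$, and $[x]=\partial e_x$, $[y]=\partial e_y$ in $H_1(L)$.
\item The disc $\Delta_y$ misses the chain spheres, and $\Delta_y\cdot v_c=\pm1$.
\item The disc $\Delta_x$ pairs with the chain spheres as $e_x-V$ does, for some integral combination $V$ of chain spheres.
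\end{enumerate}
\end{lemma}

\begin{proof}
The exceptional classes $\wt e_x,\wt e_y$ have stable $J$-holomorphic representatives. By \eqref{eq:degree} each consists of an embedded sphere meeting every ruling once, together with components of rulings. All components are disjoint from $C$, by positivity of intersections. So the extra components are chain spheres.

Suppose the section component of $\wt e_y$ has class $\wt e_y-V$. Since $\wt e_y\cdot V=0$, adjunction gives $V^2+\langle c_1,V\rangle=0$. Both terms are nonpositive, so $V=0$. It follows that the two sections have intersection number zero. They are distinct, hence disjoint. This gives (1), (3), and (4).

The symplectic area of either class is $R$ plus a constant, and $ds\wedge dt$ integrates to $R$ over the part of a section in the neck. So the integral of $\Omega$ over that part is bounded independently of $R$. On a holomorphic section, $\Omega$ is the squared norm of the difference between the $t$-derivative and the suspension vector field.

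For large $R$ there is therefore a slice on which both sections are $C^0$-close to closed orbits of period one. Each of these loops lies in a thin tube around one of the two fixed orbits of $\phi$. Their classes in $H_1(L)$ are $\partial e_x$ and $\partial e_y$, which differ by \Cref{prop:center}(2). So they lie in different tubes.
\end{proof}

\subsection{The broken ruling}

\begin{lemma}\label{lemma:ruling}
The manifold $X$ contains exactly one broken ruling $\Theta$. It consists of the two chains and two $(-1)$-spheres $E,E'$. The sphere $E'$ is a leaf of multiplicity one that meets $\Delta_y$ and misses $\Delta_x$. The sphere $E$ joins the two chains, and $D\cdot E=1$.
\end{lemma}

\begin{proof}
Suppose $X$ contains $j\ge1$ broken rulings. The rulings are parametrized by the disc $\Delta_y$, and $\chi(X)=r+2$. So the broken rulings have $r+j$ components in total, of which $j+1$ are $(-1)$-spheres.

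Each broken ruling contains a $(-1)$-sphere of multiplicity one, where it meets $\Delta_y$. It contains a second $(-1)$-sphere, because $\langle c_1,\Phi\rangle=2$ and $c_1$ is nonpositive on chain spheres. Hence $2j\le j+1$, and $j=1$. Since $E'\cdot\Phi=0$, the sphere $E'$ is a leaf. Thus $E$ joins the chains.

If $\Delta_x$ met $E'$, then $\Delta_x$ and $\Delta_y$ would define the same functional on $H_2(X)$, hence on $H_2(P_+)$. This would give $[x]=[y]$ in $H_1(L)$, which is false.

Let $\cT$ be the union of the components other than $E'$. It can be blown down to a smooth point, so its lattice is unimodular. Together with the primitive class $\Phi$ it therefore spans $H_2(X)$. Write $v_c=\alpha E+\beta E'$ modulo chain spheres. Pairing with $\Delta_y$ gives $\beta=\pm1$. Pairing with $D$ then shows that $D\cdot E$ divides $D\cdot E'$, and hence divides the pairing of $D$ with every class. But $D$ pairs onto $\Z$, since $H_1(X\setminus D)=0$. So $D\cdot E=1$.
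\end{proof}

Let $f$ be the framing of $y$ given by $\Delta_y$. The boundary $Y$ of $X\setminus N(\Delta_y)$ is the result of $f$-surgery on a section of $S^1\times S^2$, so $Y\cong S^3$. Let $y^*\subset Y$ be the dual knot. Then $y^*$ is an axis for which $K$ is an $n$-braid and $x$ is a $1$-braid.

The manifold $X\setminus N(\Delta_y\cup\cT)$ is a homology cobordism from $\partial N(\cT)\cong S^3$ to $Y$. In it, $D$ and $\Delta_x$ give a concordance from a link $K_0\cup x_0$ to $K\cup x$. This link can be read off from the graph of $\Theta$. The knot $K_0$ is the link of a plane curve branch with resolution graph $\cT$. The knot $x_0$ is the link of a smooth branch, since $\Delta_x$ meets a component of multiplicity one.

We recall some facts about plane branches \cite{EN85}. As $E$ separates $\cT$ into pieces of determinants $d<k$, the knot $K_0$ is the $(d,k)$-cable of an algebraic knot, possibly trivial. The framing $\lambda$ is the cabling slope $dk$. The multiplicity of the branch is at least $d$, with equality only if $K_0=T(d,k)$. The linking number $\ell=\lk(K_0,x_0)$ lies between the multiplicity and $k$.

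\begin{lemma}\label{lemma:torus}
We have $\ell=d$. Hence $K_0=T(d,k)$, and $x_0$ is the axis of its standard $d$-strand braid.
\end{lemma}

\begin{proof}
Linking numbers and framings are preserved by the concordance. So in $H_1(L)$ we have $[x]=\ell\mu+[y]$ and $dk\mu+n[y]=0$. By \Cref{prop:center}(2), $k\ell\mu=dk\mu$. Since $\mu$ has order $n$ and $k$ is prime to $n$, we get $\ell\equiv d$ modulo $n$.

If $k=n\pm1$, the bounds $d\le\ell\le k$ give $\ell=d$. In type GOFK they leave the further possibility $\ell=k$. The first homology of $dk$-surgery on $K_0$ is $\Z/dk$, the sum of the discriminant groups of the two chains, and $x_0$ represents $\ell$. By \Cref{lemma:sections}(4) and \Cref{prop:center}(1), its component in $\Z/d$ vanishes. So $d\mid\ell$, which excludes $\ell=k$.
\end{proof}

\subsection{The Poincar\'e--Birkhoff argument}

Let $N_0$ be the exterior of $K_0\cup x_0$, and $N_1$ the exterior of $K\cup x$ in $Y$. The manifold $N_0$ fibers in the class $\lk(\cdot,x_0)$, with fiber a disc with $d$ holes.

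\begin{lemma}\label{lemma:pb}
The manifold $N_1$ fibers in the class $\lk(\cdot,x)$, with fiber a disc with $d$ holes. The knot $y^*$ meets each fiber once.
\end{lemma}

\begin{proof}
Blow up the two fixed points of $\phi$ to circles. We get a homeomorphism of a closed annulus that preserves a measure of full support. It has no fixed points, by \Cref{thm:two} and because the prongs are rotated. Its mapping torus is the exterior of $x\cup y$.

The class $\lk(\cdot,x)$, computed in $Y$, takes the value $1$ on the meridian of $x$. It therefore measures rotation numbers for some lift of the annulus map. The orbit $K$ has rotation number $d/n>0$. By Franks' form of the Poincar\'e--Birkhoff theorem \cite{Fra88}, an orbit with rotation number at most $0$ would force a fixed point. So every invariant measure has positive rotation number.

By the Schwartzman--Fried criterion \cite{Fri82}, the class is dual to a cross-section of the suspension flow. Thus the exterior of $x\cup y$ is fibered by annuli that are transverse to $K$ and meet it $d$ times. Their boundary slope on $y$ is $f$. Filling along $f$ caps them off to discs meeting $y^*$ once.
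\end{proof}

\subsection{The concordance}

\begin{lemma}\label{lemma:ribbon}
There is a homeomorphism $N_0\to N_1$ that agrees on the boundary with the identification given by the concordance.
\end{lemma}

\begin{proof}
Let $U$ be the exterior of the concordance. It is a homology cobordism from $N_0$ to $N_1$.

We first show that $\pi_1N_1\to\pi_1U$ is onto. The rulings map $X\setminus(\Theta\cup D\cup\Delta_x\cup\Delta_y)$ to a punctured disc. This map is a bundle with connected fibers away from the isolated rulings tangent to $D$, and a push-off of $\Delta_y$ is a section of it. So the fundamental group is generated by one fiber and the boundary of this section, all of which can be taken in $N_1$. Restoring $E'$ passes to a quotient, which is $\pi_1U$.

Let $\wt U$ be the infinite cyclic cover for $\lk(\cdot,x)$, and let $G=\pi_1\wt U$. By \Cref{lemma:pb}, the free group $F_d$ of a fiber of $N_1$ surjects onto $G$. Since $U$ is a homology cobordism, $H_*(\wt U;\Q)$ is finite dimensional. So $\wt U$ satisfies $3$-dimensional Poincar\'e duality over $\Q$ \cite{Mil68}.

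The boundary of $\wt U$ is homotopy equivalent to a closed surface of genus $d$, and $H_1(\wt U,\partial\wt U)=0$. Duality gives $H_2(\wt U;\Q)=0$ and $\dim H_1(\wt U;\Q)=d$. By the rational form of Stallings' theorem \cite{Sta65}, $F_d\to G$ is injective. Hence $\pi_1N_1\cong\pi_1U$.

As $N_1$ is aspherical, there is a retraction $U\to N_1$ that is the projection on the vertical boundary. Its restriction to $N_0$ is a homeomorphism on the boundary. It has degree one, so it is onto on fundamental groups. It maps the fiber subgroup $F_d$ onto the fiber subgroup $F_d$, and free groups of finite rank are Hopfian. So it is an isomorphism on fundamental groups. Waldhausen's theorem \cite{Wal68} finishes the proof.
\end{proof}

\begin{proof}[Proof of \Cref{thm:surgery}]
Combine \Cref{lemma:torus,lemma:ribbon}.
\end{proof}

\section{The position of the fixed point}\label{sec:position}

We keep the notation of the previous section. Let $L'$ be the result of $\lambda$-surgery on $K\subset Y$. It is a connected sum of lens spaces of orders $d$ and $k$. The manifold $M_y=L\setminus N(y)$ is also the exterior of $y^*$ in $L'$. It is irreducible and has $H_1(M_y)=\Z$, because $y$ generates $H_1(L)$.

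\subsection{The orbit is a torus knot}

\begin{prop}\label{prop:seifert}
The manifold $M_y$ is Seifert fibered over the disc, with singular fibers of orders $d$ and $k$ and with fiber slope $f$. In particular, $y^*$ meets a reducing sphere of $L'$ in two points.
\end{prop}

\begin{proof}
Let $y_0\subset L$ be a meridian of $v_c$. It is a torus knot homologous to $\pm y$, and its rational Seifert surface has $-\chi=dk-d-k$. Let $W_0$ be the $2$-handle cobordism for $v_c$, from the boundary of the two chains to $L$. The third manifold in its surgery triangle is the lens space with $a_c$ replaced by $a_c-1\ge2$, of order $n^2-dk$. By exactness \cite{OS04}, $W_0$ induces a map of rank $dk$ on $\HF$.

Let $W$ be the $2$-handle cobordism from $L'$ to $L$ with cocore $\Delta_y\subset P_+$. The disc $\Delta_y$ misses the chain spheres, and we may assume it misses the arc that joins the two chains. So $W_0$ is a composition of cobordisms whose last factor is $W$. Hence $W$ also induces an injective map on $\HF(L')$.

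The third manifold in the triangle of $W$ therefore has $\dim\HF=n^2-dk$. Its first homology has order $n^2\pm dk$, so it is an L-space of order $n^2-dk$. Thus the meridian of $y$ lies strictly between two other L-space slopes. By \Cref{thm:floersimple}, $y$ is Floer simple and has a rational Seifert surface $S$ with
\begin{equation}\label{eq:genus}
2g(S)-1=-\chi(S)\le dk-d-k.
\end{equation}
The boundary of $S$ is connected, and its distance from $f$ is $|H_1(L')|=dk$.

Matignon and Sayari \cite{MS03} proved the following. If an irreducible manifold with incompressible torus boundary has a reducible filling whose slope is at distance more than $2g-1$ from the boundary slope of an incompressible surface of genus $g$, then some reducing sphere meets the core of the filling twice. So $M_y$ contains an essential annulus of slope $f$. After filling, its two sides become punctured lens spaces of orders $d$ and $k$.

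The surface $S$ meets this annulus in $dk$ arcs. Its part in a solid torus side has Euler characteristic at most $k$. Its part in a side with incompressible boundary has Euler characteristic at most $0$. If either side were not a solid torus, we would have $-\chi(S)\ge dk-k$, contradicting \eqref{eq:genus}.
\end{proof}

Since $f$ is a longitude of $y$, every essential annulus in $M_y$ extends across $N(y)$ to a Heegaard torus of $L$. We now treat the two alternatives in \Cref{prop:center}(3).

\subsection{The case $2d>n$}

\begin{prop}\label{prop:large}
If $2d>n$ and $k=n-1$, then $K^*$ is $1$-bridge.
\end{prop}

\begin{proof}
Choose an essential annulus in $M_y$ that meets $K^*$ minimally. It does meet $K^*$, since $Y$ is a sphere. Let $V_d,V_k$ be its sides. The core of $V_k$ has period $\pm1$, because $y$ is $k$ times that core. By \Cref{lemma:core}, it suffices to find a Scharlemann disc on the $V_k$ side. Suppose there is none.

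The punctured annulus is essential in $M\setminus N(y)$. By Roussarie--Thurston general position \cite{Thu86}, we may assume that it is transverse to the fibers except for saddles, which lie in distinct fibers. It then meets each regular fiber in essential arcs and circles. Such a fiber is a disc with $n$ vertices of the same sign, and only two edge endpoints lie on its outer boundary.

If the annulus meets $K^*$ at least four times, some label has no edge running to the outer boundary. Following that label gives a cycle, and hence a Scharlemann disc. If it meets $K^*$ twice and there is no cycle, the graph is a path through all the vertices. Closing the path across $y$ gives Scharlemann discs on both sides, contrary to assumption. So every regular fiber contains a Scharlemann disc on the $V_d$ side that is disjoint from $y$.

In $L'$, such a disc with $h$ corners exhibits a lens space summand of order $h$ on the $V_d$ side. So $h=d$. Discs on different arcs of $K^*$ would exhibit two summands. Two discs on the same arc would use $2d>n$ corners. Hence each regular fiber contains exactly one such disc.

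On passing a saddle in one direction, the part of the fiber in $V_d$ is cut along an arc. This arc cannot lie in the Scharlemann disc, since it would cut it into two Scharlemann discs. So the disc persists through every saddle, with the same set of $d$ vertices. This set is then invariant under the monodromy, which is an $n$-cycle. That is impossible, since $0<d<n$.
\end{proof}

\subsection{The case $2d<\min(k,n)$}

We first prove a lemma about words. Let
\[\Gamma=\Z/d*\langle\xi\rangle,\qquad \overline\Gamma=\Gamma/\langle\!\langle\xi^k\rangle\!\rangle=\Z/d*\Z/k.\]
The \emph{weight} of a word in $\Gamma$ is the sum of its $\xi$-exponents.

\begin{lemma}\label{lemma:words}
Suppose $2d<\min(k,n)$. Let $w\in\Gamma$ be cyclically reduced of weight $k-n$, with every $\xi$-exponent at least $-d$. If the image of $w$ in $\overline\Gamma$ has cyclic syllable length two, then so does $w$.
\end{lemma}

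\begin{proof}
A word traces a path in the Bass--Serre tree of $\overline\Gamma$. The paths traced by subwords of $w$ never turn back at a vertex of type $\Z/d$. Call a subword of the cyclic word $w$ an \emph{excursion} if it begins and ends with a $\Z/d$-syllable, contains a $\xi$-syllable, and traces a closed path.

We claim that every excursion has weight at least $k$. We use induction on the length. We may assume that the path does not return to its starting vertex before the end. Suppose it visits its first vertex of type $\Z/k$ exactly $j$ times. Between these visits there are $j-1$ shorter excursions.

The $j$ exponents read at that vertex add up to a multiple of $k$. This multiple exceeds $-jk/2$, and it is nonzero if $j=1$. So it is at least $(2-j)k$. The total weight is at least $(j-1)k+(2-j)k=k$, as claimed.

The image of $w$ translates an axis by two edges. Cut the bi-infinite path of $w$ at its first visits to three consecutive vertices of the axis. This writes a cyclic permutation of $w$ as
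\[w_0\,\xi^{e_1}w_1\cdots w_{j-1}\,\xi^{e_j},\]
where $w_1,\dots,w_{j-1}$ are excursions, and $w_0$ is an excursion or a single syllable. If $j\ge2$, the weight is at least $(j-1)k-jd\ge k-2d>k-n$. If $j=1$ and $w_0$ is an excursion, it is at least $k-d>k-n$. So $j=1$ and $w_0$ is a single syllable.
\end{proof}

\begin{prop}\label{prop:small}
If $2d<\min(k,n)$, then $K^*$ is $1$-bridge.
\end{prop}

\begin{proof}
Let $Y=V_1\cup V_2$ be the genus one splitting whose torus contains $K=T(d,k)$, with $x$ the core of $V_2$. Let $A$ be the annulus $\partial V_2\setminus N(K)$. Attaching a $2$-handle to $V_i$ along $K$ gives a punctured lens space $B_i$, with $\pi_1B_1=\Z/d$ and $\pi_1B_2=\Z/k$. We have $L'=B_1\cup_\Sigma B_2$, where the sphere $\Sigma$ is $A$ capped off by two discs.

\emph{Step 1: the word of $y^*$.} The quotient of $\pi_1N_1$ by the Seifert fiber is $\Gamma$, with the splitting given by $A$. We choose $\xi$ so that the meridian of $x$ is $\xi^k$. The meridian of $K$ then has weight $-1$. Since $\lk(y^*,x)=1$ and $\lk(y^*,K)=n$, the class $w$ of $y^*$ has weight $k-n$. Its image in $\overline\Gamma=\pi_1L'$ has cyclic syllable length two, by \Cref{prop:seifert} and because $y^*$ generates $H_1(L')$.

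By \Cref{lemma:pb} and the uniqueness of fibrations in a cohomology class, $y^*$ is isotopic in $N_1$ to a section of the standard disc fibration $\theta\colon Y\setminus x\to S^1$. Choose such a section with the least number $2l$ of intersections with $A$. An arc of $y^*$ that is homotopic into $A$ could be pushed across $A$ through sections. So the arcs of $y^*$ spell $w$ as a cyclically reduced word with $2l$ syllables. We want to show that $l=1$.

Suppose $l\ge2$. The planar surface $\Sigma\setminus N(y^*)\subset M_y$ has boundary of fiber slope and is not an annulus. By \Cref{prop:seifert} it is compressible. A compressing disc cuts off a ball from $B_1$ or $B_2$, and this ball contains an arc $a$ of $y^*$. The arcs in $B_1$ are homotopically nontrivial, so the ball lies in $B_2$. We shall show that every arc in the ball has exponent $k$, and every other arc in $B_2$ has exponent at least $-d$. Then \Cref{lemma:words} gives $l=1$, a contradiction.

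\emph{Step 2: arcs in the ball.} Let $\psi$ be the longitudinal coordinate on $V_2$. The arcs of $y^*\cap V_2$ lie over disjoint intervals of $\theta$. Adding a function of $\theta$ to $\psi$, we can make any chosen set of them into small boundary-parallel arcs in the meridian disc $\psi=0$. The knot $K$ becomes a $\theta$-monotone curve on $\partial V_2$ with $d$ equally spaced strands. We may take these strands to be linear over each chosen interval and over each gap between the intervals.

Do this for the single arc $a$, of exponent $e\ne0$. It cuts the meridian disc into two discs, which form a cut system for the handlebody $V_2\setminus N(a)$. In the dual generators, $K$ reads
\[\prod_{j=1}^d\alpha^{p_j}\eta^{r_j},\qquad \sum p_j=e,\quad \sum r_j=k-e.\]
The $p_j$ differ from each other by at most one, and so do the $r_j$.

The group with this one relator is $\pi_1(B_2\setminus a)$. It has an element of order $k$, because $a$ lies in the ball. By the torsion theorem for one-relator groups \cite{KMS60}, the relator is a $k$-th power. If $e\ne k$, it contains both letters and has at most $d<k$ syllables in $\alpha$, which is impossible. So $e=k$.

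\emph{Step 3: arcs outside the ball.} Let $a'$ be an arc in $B_2$ outside the ball, and suppose its exponent $e'$ is less than $-d$. Straighten both $a$ and $a'$. In the genus three handlebody $V_2\setminus N(a\cup a')$, after inverting one generator, $K$ reads
\[\prod_{j=1}^d\alpha^{p_j}\eta^{r_j}\beta^{q_j}\eta^{r'_j},\qquad \sum p_j=k,\quad \sum q_j=\sum r_j+\sum r'_j=-e'.\]
Within each of the four families, the exponents differ by at most one. Adding an integer to $\psi$ over the interval of $a'$ changes $\sum r_j$ by a multiple of $d$. So we may assume $0\le\sum r_j<d$.

The word is now positive. All $p_j$ and $q_j$ are positive, some $p_j$ and some $q_j$ are at least $2$, some $r_j$ is zero, and some $r'_j$ is positive. So the cyclic word contains
\[\alpha\alpha,\quad \beta\beta,\quad \alpha\beta,\quad \beta\eta,\quad \eta\alpha.\]
If $\sum r_j=0$, it also contains $\eta\eta$. Otherwise it also contains $\alpha\eta$ and $\eta\beta$. In both cases the Whitehead graph has a cycle through all six vertices. By Whitehead's lemma \cite{Whi36}, the word lies in no proper free factor. Hence the complement of $K$ in the boundary of the handlebody is incompressible.

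By Jaco's handle addition lemma \cite{Jac84}, $B_2\setminus N(a\cup a')$ has incompressible boundary. But the disc that cuts off the ball separates $a$ from $a'$, and so compresses this boundary. Thus $e'\ge-d$, and we conclude that $l=1$.

\emph{Step 4: the bridge position.} Now $y^*$ meets each $V_i$ in one $\theta$-monotone arc. Such an arc is trivial, so $H_i=V_i\setminus N(y^*)$ is a handlebody. The annulus $\Sigma\setminus N(y^*)$ is essential in $M_y$, and it extends to a Heegaard torus of $L$. The knot $K^*$ meets each of the two solid tori in one arc, and the exteriors of these arcs are $H_1$ and $H_2$. An arc in a solid torus whose exterior is a handlebody is trivial \cite{Gor87}. So $K^*$ is $1$-bridge.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Lens space surgeries}

\begin{proof}[Proof of \Cref{thm:main}]
We may assume that $K$ is hyperbolic, and it suffices to show that $K^*$ is $1$-bridge. If both cores have period $\pm1$, this is \Cref{prop:bothcores}. Otherwise \Cref{thm:surgery} applies. By \Cref{prop:center}(3), one of \Cref{prop:large,prop:small} then gives the conclusion.
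\end{proof}

\begin{proof}[Proof of \Cref{cor:lens}]
By \Cref{thm:classes}, the types BGIII and SPOR occur only in (L3).
\end{proof}

\subsection{Floer simple knots}

\begin{proof}[Proof of \Cref{cor:simple}]
Let $J$ be Floer simple and homologous to $J_0$. By \cite[Theorem 1.2, Corollary 5.3]{NW14}, $J$ has the same rational genus as $J_0$ and is fibered. The number of boundary components of the fiber, and their distance from the meridian, depend only on the homology class. So the fiber is planar with longitudinal boundary, and $J$ has a longitudinal $S^1\times S^2$ surgery; compare \cite{GLL26}. By \Cref{thm:main}, $J$ is simple. A homology class contains only one simple knot.
\end{proof}

\subsection{The two remaining types}\label{subsec:remaining}

For type BGIII, the vertex that has to be deleted need not have period $\pm1$. For example, $L(81,31)$ has plumbings with weights $(2,4,\underline{3},3,2)$ and $(3,2,3,\underline{3},3)$. When $\rho_1=1$, the underlined vertices have periods $-2$ and $3$. To run the argument of \Cref{lemma:pb} one would need to count orbits of these periods. The theorem of Alfieri and Tsang \cite{AT25} counts short orbits only after the singular orbits have been drilled out, and we do not know the Floer homology of the drilled manifold.

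For type SPOR there is a suitable vertex of period $\pm1$, but $d$, $k$, and $n$ satisfy neither alternative of \Cref{prop:center}(3). We leave both types open.

\end{document}
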